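\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bM}{\mathbf M}
\newcommand{\cc}{\mathbf c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ep}{\epsilon}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
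\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The fractal dimension of Liouville quantum gravity exceeds Watabiki's prediction for spanning-tree weighted maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an explicit algebraic lower bound for the fractal dimension $d_\gamma$ of $\gamma$-Liouville quantum gravity, valid for every $\gamma\in(0,2)$. It shows that $d_\gamma$ is strictly larger than Watabiki's prediction for all $\gamma\in(0,1.57]$. The prediction is therefore false for spanning-tree weighted, bipolar-oriented, and Schnyder-wood decorated random planar maps. For example, we get $d_{\sqrt2}>3.5739$, whereas the predicted value is $3.5615\dots$ and the formula which best fits simulations gives $3.5773\dots$. The proof does not compare with the solvable case $\gamma=\sqrt{8/3}$. It rests on an exact integration by parts formula for the law of a metric ball, which expresses a $3\times3$ covariance matrix in terms of $\gamma$ and one growth exponent. The bound is the statement that this matrix is positive semidefinite.
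\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec-intro}

\subsection{Overview}

For $\gamma\in(0,2)$, $\gamma$-Liouville quantum gravity (LQG) is the random geometry obtained, formally, by multiplying the Euclidean metric tensor by $e^{\gamma h}$, where $h$ is a Gaussian free field (GFF). Distances in this geometry are governed by one exponent $d_\gamma>2$, introduced in~\cite{dzz,dg}. Ding and Gwynne~\cite{dg} proved that it gives both the volume growth of balls in several families of random planar maps and the scaling of the natural regularizations of LQG distance. The LQG metric was constructed afterwards~\cite{dddf,gm-unique}, and $d_\gamma$ is its Hausdorff dimension~\cite{gp-kpz}.

Computing $d_\gamma$ is a central open problem, and the only known value is $d_{\sqrt{8/3}}=4$. The reference point for this problem has long been the prediction of Watabiki~\cite{watabiki},
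\begin{equation}\label{eqn-wat}
d_\gamma^{\mathrm{Wat}}=1+\frac{\gamma^2}{4}+\frac14\sqrt{(4+\gamma^2)^2+16\gamma^2}.
\end{equation}
Ding and Goswami~\cite{ding-goswami} showed that~\eqref{eqn-wat} fails when $\gamma$ is below an unspecified small constant. This says nothing about the values of $\gamma$ attached to the classical planar map models, and the explicit bounds of~\cite{dg,gp-bounds} all allow~\eqref{eqn-wat}. The simulations of Barkley and Budd~\cite{barkley-budd} disagree with~\eqref{eqn-wat} for these models. They agree closely with the expression
\begin{equation}\label{eqn-quad}
d_\gamma^{\mathrm{Quad}}=2+\frac{\gamma^2}{2}+\frac{\gamma}{\sqrt6},
\end{equation}
which was written down in~\cite{dg} as a simple guess.

In this paper we prove that~\eqref{eqn-wat} is false on an explicit interval which contains $\gamma=1$, $\sqrt{4/3}$ and $\sqrt2$. We do so through a lower bound for $d_\gamma$ which, at these values, is within $0.3\%$ of~\eqref{eqn-quad}.

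\subsection{Main results}

Throughout the paper we write
\begin{equation}\label{eqn-params}
Q=\frac2\gamma+\frac\gamma2,\qquad \xi=\frac{\gamma}{d_\gamma},\qquad \lambda=1-\xi Q=1-\frac{2+\gamma^2/2}{d_\gamma},\qquad \cc=25-6Q^2 .
\end{equation}
Here $\lambda$ is the distance exponent of Liouville first passage percolation~\cite[Theorem 1.5]{dg} and $\cc$ is the matter central charge. Watabiki's prediction is equivalent to $\lambda=\xi^2$.

\begin{thm}[Lower bound for $d_\gamma$]\label{thm-main}
For every $\gamma\in(0,2)$ we have $\lambda>0$ and
\begin{equation}\label{eqn-main}
\frac1{\xi^2}\geq\Gamma(\lambda):=\frac{2}{\lambda(1+\lambda)}-\frac{25+8\lambda}{2(3+\lambda^2)} .
\end{equation}
Equivalently, $d_\gamma\geq\ul d_\gamma$, where $\ul d_\gamma$ is the unique solution $d>2+\gamma^2/2$ of
\begin{equation}\label{eqn-root}
\frac{d^2}{\gamma^2}=\Gamma\Big(1-\frac{2+\gamma^2/2}{d}\Big).
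\end{equation}
\end{thm}

\begin{table}[ht]
\centering
\begin{tabular}{l|c|c|c|c|c}
 & earlier lower bound & $d_\gamma^{\mathrm{Wat}}$ & $\ul d_\gamma$ & $d_\gamma^{\mathrm{Quad}}$ & upper bound\\ \hline
$\gamma=1$ & 2.7991 & 2.8507 & \textbf{2.9002} & 2.9082 & 3.1196\\
$\gamma=\sqrt{4/3}$ & 3.0644 & 3.0971 & \textbf{3.1330} & 3.1380 & 3.2849\\
$\gamma=\sqrt2$ & 3.5504 & 3.5615 & \textbf{3.5739} & 3.5773 & 3.6329\\
$\gamma=\sqrt{8/3}$ & 4 & 4 & 3.9964 & 4 & 4\\
$\gamma=\sqrt3$ & 4.1892 & 4.2122 & \textbf{4.2033} & 4.2071 & 4.2155\\
$\gamma\to2^-$ & 4.7748 & 4.8284 & \textbf{4.8121} & 4.8164 & 4.8361
\end{tabular}
\caption{The bound of Theorem~\ref{thm-main} next to the two candidate formulas. The outer columns are the explicit bounds of~\cite{dg,gp-bounds}. All entries are truncated after four decimals.}\label{table}
\end{table}

\begin{cor}[Failure of Watabiki's prediction]\label{cor-wat}
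We have $d_\gamma>d_\gamma^{\mathrm{Wat}}$ for every $\gamma\in(0,1.57]$.
\end{cor}

By~\cite[Theorem 1.6]{dg}, in each of the infinite random planar maps below, the graph distance ball of radius $r$ around the root a.s.\ has $r^{d_\gamma+o_r(1)}$ vertices, with $\gamma=\sqrt2$, $\sqrt{4/3}$ and $1$ respectively. This gives the following.

\begin{cor}[Ball volumes in random planar maps]\label{cor-maps}
The ball volume exponent is larger than $3.5739$ for the uniform infinite spanning-tree decorated map, larger than $3.1330$ for the uniform infinite bipolar-oriented map, and larger than $2.9002$ for the uniform infinite Schnyder-wood decorated triangulation. In all three cases it differs from Watabiki's prediction.
\end{cor}

We do not compute $d_\gamma$, and we prove no new upper bound. Our inequality is not an equality at $\gamma=\sqrt{8/3}$, so earlier bounds are better in a small neighborhood of this point, and Corollary~\ref{cor-wat} does not reach all the way to $\sqrt{8/3}=1.63\dots$. As $\gamma\to0$, the bound of~\cite{ding-goswami} is stronger than ours.

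\subsection{Discussion of the proof}

Take a filled LQG metric ball $K$ and map its complement to the unit disk. The boundary values of the field, transformed by the LQG coordinate change rule, extend to a random harmonic function $H$. The proof has two halves.

\emph{The ball cannot grow too fast.} The ball advances quickly where $H$ is very negative, while its capacity takes a macroscopic time to double. This limits how much $H$ can fluctuate. Roughly speaking, the mean of $e^{-\xi H}$ on the circle of radius $1-\delta$ is of order $\delta^{-m}$ for an exponent $m\leq\lambda$. If $H$ fluctuated like the harmonic part of a free-boundary GFF we would have $m=\xi^2$, which is how Watabiki's formula arises from this point of view.

\emph{Conformal covariance forces $H$ to fluctuate.} The image of $K$ under a conformal map defined near $K$ is a metric ball for the transformed field. The law of the transformed field is absolutely continuous with respect to the original one. Differentiating gives an integration by parts formula, or Ward identity, for the law of $(K,H)$. Its density term is the stress tensor of $H$ plus $\cc/12$ times the Schwarzian derivative of the uniformizing map. We know very little about the law of the ball, but this formula determines all the covariances among three particular random variables, in terms of $\gamma$, $\xi$ and $m$. Positivity of the covariance matrix bounds $m$ from below.

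The only loss in the argument is that the third variable is not exactly a linear combination of the first two. The defect consists of the Schwarzian term and a quadratic term in $H$ with coefficient $(\xi(Q-\xi)-1)/4$, which equals $-1/12$ at $\gamma=\sqrt{8/3}$. The defect enters through its square, which explains why the loss is small.

\subsection{Related works}

The strongest explicit bounds in~\cite{dg,gp-bounds} for the values in Table~\ref{table} start from $d_{\sqrt{8/3}}=4$ and compare first passage percolation at different parameters. Cardoso-Perell\'o and Contreras-Hip~\cite{cpch} recently improved the bounds of~\cite{gp-bounds} by a non-explicit amount. The inequality $\lambda\geq0$ is due to Ang~\cite{ang}.

Several ingredients of our proof come from elsewhere. Describing growth on LQG by the harmonic function $H$ is the idea behind quantum Loewner evolution~\cite{qle}, and Dub\'edat and Falconet~\cite{df} studied this function for metric balls. The first half of the proof is a version of the electrostatic scaling relation for Laplacian growth~\cite{halsey}. Ward identities for the GFF are treated in~\cite{kang-makarov}, and integration by parts formulas of the type we use are known for SLE loop measures~\cite{chavez-pickrell,baverez-jego}. The Jacobian computed in Section~\ref{sec-ward} is Polyakov's ghost central charge $26$~\cite{polyakov}. Using a Gram matrix at level two to constrain exponents is familiar from~\cite{fqs}, and second order positivity is also the basis of the integral means estimates in~\cite{hedenmalm-shimorin}. To our knowledge, neither the Ward identity for metric balls nor its application to $d_\gamma$ has appeared before.

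\subsection{Outline}

\noindent In \textbf{Section~\ref{sec-prelim}} we list the properties of the LQG metric that we use, define a growth exponent $k$, and deduce the main results from two propositions about $k$.
\medskip

\noindent In \textbf{Section~\ref{sec-growth}} we prove the first proposition, which says that $1+\xi Q\leq k\leq2$.
\medskip

\noindent In \textbf{Section~\ref{sec-ward}} we prove the Ward identity, and in \textbf{Section~\ref{sec-gram}} we use it to compute the covariance matrix, which proves the second proposition.

\section{Preliminaries}
\label{sec-prelim}

\subsection{Basic notation}

We write $\D$ for the unit disk, $\widehat\C$ for the Riemann sphere, $B_r(z)$ for Euclidean disks, and $\capa K$ for logarithmic capacity. The notation $a\preceq b$ means that $a\leq Cb$ for a deterministic constant $C$, and $a\asymp b$ means that $a\preceq b\preceq a$. Derivatives in a complex variable are Wirtinger derivatives: if $F(t)=F(0)+\alpha t+\alpha'\bar t+o(|t|)$, then $\partial_tF(0)=\alpha$. For a measure $\bP$ we write $\bP[F]$ for the integral of $F$.

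\subsection{The LQG metric}

Let $h^\C$ be a whole-plane GFF, with covariance $-\log|z-w|$ modulo additive constants and with average zero over $\partial\D$. Let
\[
h^0:=h^\C-\gamma\log|\cdot| ,
\]
and let $\E$ denote expectation for this field. Circle averages are written $h_r(z)$. We use the following facts about the $\gamma$-LQG metric $D_h$, for $h$ a GFF plus a continuous function, possibly with the above singularity at the origin~\cite{gm-unique,dfgps}.
\begin{enumerate}
\item $D_h$ is a length metric which induces the Euclidean topology. The metric balls of $D_{h^0}$ are bounded.
\item \emph{Locality.} For a deterministic open set $V$, the internal metric $D_h(\cdot,\cdot;V)$ is determined by $h|_V$.
\item \emph{Weyl scaling.} Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$.
\item \emph{Conformal covariance}~\cite{gm-conformal}. If $\Phi:V\to\widetilde V$ is a deterministic conformal map, then a.s.\ $\Phi$ is an isometry from the internal metric of $h$ on $V$ to that of $h\circ\Phi^{-1}+Q\log|(\Phi^{-1})'|$ on $\widetilde V$.
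\item \emph{Moments}~\cite[Theorem 1.9]{dfgps}. If $V$ is a connected open set and $A_1,A_2\subset V$ are disjoint, connected, compact and not singletons, then $D_{h^\C}(A_1,A_2;V)$ has finite moments of all orders.
\end{enumerate}

\begin{lem}\label{lem-net}
Fix $b\in(0,1)$. For $\ep>0$ and $|z|\geq\ep$ there is a random variable $W_\ep(z)$, with each moment bounded uniformly in $\ep$ and $z$, such that every connected set $A$ of Euclidean diameter at least $b\ep$ which meets $B_{2\ep}(z)$ satisfies
\[
D_{h^0}\big(A,B_{\ep/2}(z)\big)\leq W_\ep(z)\,\ep^{\xi Q}e^{\xi h^0_{\ep/2}(z)} .
\]
\end{lem}
\begin{proof}
Use a square grid of mesh $b\ep/100$ centered at $z$. Consider the $3\times1$ and $1\times3$ grid rectangles which are contained in $B_{5\ep}(z)$ and lie at distance at least $b\ep/100$ from the origin. In each of them choose a crossing in the long direction whose length is at most twice the infimum. The union of these crossings contains a connected set which meets $B_{\ep/2}(z)$ and every $A$ as in the statement. On the rectangles, $-\gamma\log|\cdot|$ is at most $-\gamma\log|z|+O(1)$. The law of $h^\C$ modulo constants is invariant under translation and scaling, so properties 3--5 bound the total length of the crossings in the required way.
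\end{proof}

For $s>0$, let $K_s$ be the closed $D_{h^0}$-ball of radius $s$ around the origin, together with its bounded complementary components. For a compact interval $I\subset(0,\infty)$, Lemma~\ref{lem-net} with $\ep=5\max I$ and $z=3\ep/2$ shows that
\begin{equation}\label{eqn-window}
\operatorname{Leb}\{s:\capa K_s\in I\}\quad\text{has finite moments of all orders.}
\end{equation}

\subsection{The ball seen from a point of its complement}

Let $\bP$ be the infinite measure obtained by setting $h=h^0+C$, where $C$ is sampled from Lebesgue measure on $\mathbb R$. It does not depend on how $h^\C$ is normalized. Let $K$ be the filled $D_h$-ball of radius $1$ around the origin, so that $K=K_s$ for $s=e^{-\xi C}$. If $X\geq0$ is a function of $h$ modulo additive constants and $F\geq0$, then a change of variables gives
\begin{equation}\label{eqn-time}
\bP\big[e^{-\xi h_r(z)}XF(K)\big]=\frac1\xi\,\E\Big[e^{-\xi h^0_r(z)}X\int_0^\infty F(K_s)\,ds\Big].
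\end{equation}

Let $U=\widehat\C\setminus K$ and let $G$ be the Green's function of $U$ with pole at $\infty$. By locality, $K$ is a local set in the sense of~\cite{ss-contour}; see~\cite[Section 2]{gm-local}. Hence
\begin{equation}\label{eqn-markov}
h|_U=h^U+\fh-\gamma G ,
\end{equation}
where $\fh$ is harmonic on $U$, including at $\infty$, and given $(K,\fh)$ the field $h^U$ is a zero-boundary GFF on $U$. To see this under $\bP$, normalize $h^\C$ on $\partial B_r(0)$, condition on $C$, work on the event $\ol{B_r(0)}\subset K$, and let $r\to0$.

A \emph{frame} is a conformal map $g$ from $\D$ onto $U$. We attach to it the harmonic function
\begin{equation}\label{eqn-H}
H:=\fh\circ g+Q\log|g'|-2Q\,G\circ g .
\end{equation}
The last term removes the singularity at the pole of $g$ and does not change boundary values. Thus $H$ is the harmonic function on $\D$ with the boundary values of $h\circ g+Q\log|g'|$. Put $u=g^{-1}(\infty)$. When $u\neq0$ we expand
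\begin{equation}\label{eqn-coeffs}
g(w)=z+R\,(w+c_2w^2+c_3w^3+\cdots),\qquad H=\re\cH,\qquad \cH(w)=a_0+a_1w+a_2w^2+\cdots,
\end{equation}
with $a_0$ real, and we set
\[
\theta=\arg R,\qquad \sigma=c_3-c_2^2,\qquad x=-\log(1-|u|^2).
\]
Then $G(z)=-\log|u|$. The Schwarzian derivative of $g$ at $0$ is $6\sigma$, so $|\sigma|\leq1$ by the Kraus--Nehari inequality. The Koebe theorems give $|R|\asymp\dist(z,K)$ when $|u|$ is bounded away from zero.

A frame is determined by $(z,\theta)$. Define a measure on pairs $(h,g)$ by
\[
\bM:=\bP(dh)\otimes|R|^{-2}\,d^2z\,d\theta ,\qquad z\in U .
\]
For fixed $h$ the second factor is Haar measure on the M\"obius group of $\D$, so it is invariant under $g\mapsto g\circ M$. Let $\bM_0$ be the restriction of $\bM$ to $\{\capa K\in[1,e]\}$. Dilations of the plane, acting on $h$ by the coordinate change rule, preserve $\bM$ and do not change $H$, $u$ or $c_n$. Hence for a function $F$ of these variables,
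\begin{equation}\label{eqn-scale}
\bM\big[F\,\chi(\log\capa K)\big]=\bM_0[F]\int\chi .
\end{equation}

Finally, define a measure $\nu$ on $(0,\infty)$ and its growth exponent by
\begin{equation}\label{eqn-k}
\nu(I):=\bM_0\big[e^{-\xi a_0}1_{x\in I}\big],\qquad k:=\limsup_{n\to\infty}\frac1n\log\nu([n,n+1]).
\end{equation}

\subsection{Proof of the main results, assuming two propositions}

\begin{prop}\label{prop-growth}
The measure $\nu$ is locally finite on $[1,\infty)$, and $1+\xi Q\leq k\leq2$.
\end{prop}

We write
\begin{equation}\label{eqn-m}
\ell:=k-1,\qquad m:=\ell-\xi Q .
\end{equation}
Proposition~\ref{prop-growth} says that $0\leq m\leq\lambda$.

\begin{prop}\label{prop-gram}
The following matrix is positive semidefinite:
\begin{equation}\label{eqn-gram}
\begin{pmatrix}
m&0&-2\ell\\
0&2m(m+1)&-2\xi Q\\
-2\ell&-2\xi Q&4Q^2+\frac{\cc}{2}+4m+\frac{2}{\xi^2}(m+\ell^2)
\end{pmatrix}.
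\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Since $\ell>0$, the first row of~\eqref{eqn-gram} shows that $m>0$, so $\lambda>0$. The Schur complement of the upper $2\times2$ block is non-negative. Substituting $\cc=25-6Q^2$ and $\ell=m+\xi Q$, this reads
\[
Q^2+\frac{25}{2}-8\xi Q+\frac{2m+2(m+\xi Q)^2}{\xi^2}-\frac{4\xi^2Q^2}{m}-\frac{2\xi^2Q^2}{m(m+1)}\geq0 .
\]
The left side is increasing in $m$, so we may replace $m$ by $\lambda$. Using $\xi Q=1-\lambda$, we get
\[
\frac{3+\lambda^2}{\xi^2}+\frac{25}{2}+4\lambda-\frac{2(3+\lambda^2)}{\lambda(1+\lambda)}\geq0 ,
\]
which is~\eqref{eqn-main}. For $\lambda\in(0,1)$ we have
\[
\Gamma'(\lambda)=-\frac{2(1+2\lambda)}{\lambda^2(1+\lambda)^2}+\frac{4\lambda^2+25\lambda-12}{(3+\lambda^2)^2}\leq-\frac32+\frac{17}{16}<0 .
\]
So the left side of~\eqref{eqn-root} minus the right side increases strictly from $-\infty$ to $\infty$ as $d$ runs over $(2+\gamma^2/2,\infty)$. This gives the second formulation.
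\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor-wat} and~\ref{cor-maps}]
By the monotonicity just proved, $d_\gamma>d$ whenever the left side of~\eqref{eqn-root} is smaller than the right side at $d$. For $(\gamma,d)=(\sqrt2,3.5739)$ the two sides are $6.3863\dots$ and $6.3880\dots$. For $(\sqrt{4/3},3.1330)$ they are $7.3617\dots$ and $7.3627\dots$. For $(1,2.9002)$ they are $8.4111\dots$ and $8.4130\dots$. This gives Corollary~\ref{cor-maps}.

Now let $y=(\gamma/d_\gamma^{\mathrm{Wat}})^2$, which also equals $1-(2+\gamma^2/2)/d_\gamma^{\mathrm{Wat}}$. We have $d_\gamma>d_\gamma^{\mathrm{Wat}}$ as soon as $1/y<\Gamma(y)$, that is, as soon as $31y+31y^2+10y^3<6$. This holds for $y\leq0.1647$. Since $Q=y^{-1/2}-y^{1/2}$, the number $y$ is increasing in $\gamma$, and $y=0.1646\dots$ for $\gamma=1.57$.
\end{proof}

\section{Bounds for the growth exponent}
\label{sec-growth}

In this section we prove Proposition~\ref{prop-growth}. For the upper bound, Lemma~\ref{lem-net} limits the time which the ball spends at a given distance from a point. The following deterministic estimate limits the number of points that matter. Write $G_s$ for the Green's function of $\widehat\C\setminus K_s$ with pole at $\infty$.

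\begin{lem}\label{lem-area}
For $\delta\in(0,1)$ and $\ep>0$, let $\mathcal S_{\ep,\delta}$ be the set of $z\in\C$ for which there exists $s>0$ with
\begin{equation}\label{eqn-event}
\capa K_s\in[1,e],\qquad \dist(z,K_s)\in[\ep,2\ep),\qquad G_s(z)\in[\delta/6,\delta].
\end{equation}
Then the area of $\mathcal S_{\ep,\delta}$ is at most a universal constant times $\ep^2\delta^{-2}$.
\end{lem}
\begin{proof}
The closed metric balls are connected and vary continuously in the Hausdorff distance, so $\capa K_s$ is continuous in $s$. Parametrize the sets by $\tau=\log\capa K_s$, and let $f_\tau$ map the complement conformally onto $\{|w|>1\}$, with positive derivative at $\infty$. By the Loewner--Kufarev equation~\cite[Section 6.1]{pommerenke}, the Green's function $\log|f_\tau(z)|$ is locally absolutely continuous in $\tau$ until it reaches zero, and
\[
\partial_\tau\log|f_\tau(z)|=-p_\tau(f_\tau(z)),
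\]
where $p_\tau$ is a positive harmonic function on $\{|w|>1\}$ with $p_\tau(\infty)=1$. Harnack's inequality gives $p_\tau(w)\geq\frac13\log|w|$ for $|w|\leq e$.

Let $z\in\mathcal S_{\ep,\delta}$. After the time at which~\eqref{eqn-event} holds, and before $\tau=11$, the function $\log|f_\tau(z)|$ crosses the interval $J=[\delta/24,\delta/12]$. During this crossing, $z$ is within distance $2\ep$ of the ball, so $|f_\tau'(z)|\succeq\delta/\ep$ by the Koebe theorem. Therefore
\[
\int_0^{11}|f_\tau'(z)|^2\,p_\tau(f_\tau(z))\,1_{\log|f_\tau(z)|\in J}\,d\tau\succeq\delta^3\ep^{-2}.
\]
Integrate the left side over all $z$ and substitute $w=f_\tau(z)$. Since $p_\tau$ has mean $1$ on each circle, the result is $O(\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-growth}]
\noindent\textit{Upper bound.} Let $n\geq1$ and $\delta=e^{-n}$. If $x\in[n,n+1]$, then $G(z)\in[\delta/6,\delta]$. If also $\capa K\in[1,e]$, the distortion theorems give $|z|\preceq1$ and $\delta^2\preceq\dist(z,K)\preceq1$. We split according to the dyadic number $\ep$ with $\dist(z,K)\in[\ep,2\ep)$, which takes $O(n)$ values. Let $E_\ep(z)$ be the event that~\eqref{eqn-event} holds with $K$ in place of $K_s$. On this event $a_0=\fh(z)+Q\log\ep+O(1)$. By~\eqref{eqn-markov} and the conditional Jensen inequality,
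\[
\nu([n,n+1])\preceq\sum_\ep\ep^{-2-\xi Q}\int\bP\big[e^{-\xi h_{\ep/2}(z)}1_{E_\ep(z)}\big]\,d^2z .
\]
By Lemma~\ref{lem-net}, applied to the metric ball, the set of $s$ for which~\eqref{eqn-event} holds has Lebesgue measure at most $W_\ep(z)\ep^{\xi Q}e^{\xi h^0_{\ep/2}(z)}$. So~\eqref{eqn-time} gives
\[
\nu([n,n+1])\preceq\sum_\ep\ep^{-2}\,\E\Big[\int_{\mathcal S_{\ep,\delta}}W_\ep(z)\,d^2z\Big].
\]
Fix $\eta>0$. By Lemma~\ref{lem-area}, the points with $W_\ep(z)\leq\delta^{-\eta}$ contribute $O(n\delta^{-2-\eta})$. The remaining points contribute $O(n)$, since $z$ lies in a bounded set, $\ep^{-2}\preceq\delta^{-4}$, and $W_\ep(z)$ has all moments. Hence $\nu([n,n+1])<\infty$ and $k\leq2$.
\medskip

\noindent\textit{Lower bound.} Let $g_*$ be a frame with $g_*(0)=\infty$ and let $H_*$ be its harmonic function. If $g=g_*\circ M$ and $M(0)=w$, then $|u|=|w|$ and $a_0=H_*(w)+Q\log(1-|w|^2)$. Also $|R|^{-2}d^2z=(1-|w|^2)^{-2}d^2w$. The mean of $e^{-\xi H_*}$ on a circle centered at $0$ is at least $e^{-\xi H_*(0)}$. Thus
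\[
\nu([n,n+1])\succeq e^{(1+\xi Q)n}\,\bP\big[e^{-\xi H_*(0)}1_{\capa K\in[1,e]}\big],
\]
and the last factor is positive.
\end{proof}

\section{A Ward identity for metric balls}
\label{sec-ward}

\subsection{Two variations}

We define two first order operators on functions of $(K,g,H)$.

The first comes from changing the frame. Let $\cL$ be $\partial_t$ at $t=0$ when $g$ is replaced by $g\circ M_t$, where $M_t(w)=(w+t)/(1+\bar tw)$. The function $H$ is then replaced by $H\circ M_t+Q\log|M_t'|$, and $u$ by $M_t^{-1}(u)$. Expanding,
\begin{equation}\label{eqn-L}
\begin{gathered}
\cL a_0=\tfrac12a_1,\qquad \cL a_1=2a_2,\qquad \cL\bar a_1=-2Q,\qquad \cL\bar a_2=-\bar a_1,\\
\cL\bar\sigma=0,\qquad \cL u=-1,\qquad \cL\bar u=\bar u^2 .
\end{gathered}
\end{equation}

The second comes from deforming the ball. For $z\neq0$ and small $t\in\C$, let
\begin{equation}\label{eqn-Phi}
\Phi_t(\zeta):=\zeta+t\Big(\frac1{\zeta-z}+\frac1z\Big).
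\end{equation}
This map fixes $0$ and $\infty$ and is conformal on $\{|\zeta-z|>|t|^{1/2}\}$. Let $g$ be a frame with $g(0)=z$. By the Schiffer--Goluzin variational formula~\cite[Section 7.1]{pommerenke}, which needs no regularity of $\partial K$, there is a conformal map $g_t$ from $\D$ onto $\widehat\C\setminus\Phi_{tR^2}(K)$ with
\begin{align}
g_t(w)&=g(w)+t\Big(\frac{R^2}{g(w)-z}+\frac{R^2}{z}-\frac{g'(w)}{w}\Big)+\bar t\,w^3g'(w)+O(|t|^2),\label{eqn-schiffer}\\
\psi_t(w)&:=g_t^{-1}\circ\Phi_{tR^2}\circ g(w)=w+\frac tw-\bar t\,w^3+O(|t|^2).\label{eqn-psi}
\end{align}
The first expansion holds locally uniformly in $\D\setminus\{u\}$. The map $\psi_t$ extends across $\partial\D$ by reflection, and the second expansion holds uniformly on each annulus $\{r\leq|w|\leq1/r\}$. Let $H_t$ be the harmonic function on $\D$ with the same boundary values as
\begin{equation}\label{eqn-Ht}
H\circ\psi_t^{-1}+Q\log|(\psi_t^{-1})'| .
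\end{equation}
Here and below, boundary values are understood as the limits of the Fourier coefficients on $\{|w|=r\}$ as $r\to1$. For~\eqref{eqn-Ht} these limits exist, and they are given by contour integrals of $\cH\circ\psi_t^{-1}+Q\log(\psi_t^{-1})'$ over a fixed circle inside $\D$.

Let $\cD$ be $\partial_t$ at $t=0$ along $(\Phi_{tR^2}(K),g_t,H_t)$. To first order, $H_t-H$ has the boundary values of
\[
-\re\big[(t/w-\bar tw^3)\cH'(w)\big]+Q\re\big[t/w^2+3\bar tw^2\big].
\]
On $\partial\D$ we have $\re(\alpha w^{-n})=\re(\bar\alpha w^n)$. So $a_0$, $a_1$ and $a_2$ change by $-2\re(ta_2)$, $-3ta_3-\bar t\bar a_1$ and $-4ta_4+4Q\bar t$, respectively. The point $u$ moves to $\psi_t(u)$. Together with~\eqref{eqn-schiffer}, this gives
\begin{equation}\label{eqn-D}
\cD a_0=-a_2,\quad \cD\bar a_1=-a_1,\quad \cD\bar a_2=4Q,\quad \cD\bar\sigma=1,\quad \cD u=\frac1u,\quad \cD\bar u=-\bar u^3
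\end{equation}
and
\begin{equation}\label{eqn-Dz}
\cD z=-3c_2R+\frac{R^2}{z},\qquad \cD\bar z=0,\qquad \cD\log R=c_2^2-4c_3,\qquad \cD\log\bar R=0 .
\end{equation}

The conditional mean of $h\circ g+Q\log|g'|$ given $(K,\fh)$ is $H+(2Q-\gamma)\,G\circ g$. Its coefficients in the sense of~\eqref{eqn-coeffs} are
\begin{equation}\label{eqn-hat}
\widehat a_1=a_1+(2Q-\gamma)\frac{1-|u|^2}{u},\qquad \widehat a_2=a_2+(2Q-\gamma)\frac{1-|u|^4}{2u^2}.
\end{equation}

\begin{prop}[Ward identity]\label{prop-ward}
Let $\Theta=e^{-\xi a_0}\varphi(u)P$, where $\varphi$ is smooth with compact support in $\D\setminus\{0\}$ and $P$ is a polynomial in $a_1,a_2,\sigma$ and their complex conjugates. Then
\begin{equation}\label{eqn-ward}
\bM_0[\cL\Theta]=0\qquad\text{and}\qquad \bM_0[\cD\Theta]=\bM_0\Big[\Big(Q\widehat a_2-\frac14\widehat a_1^{\,2}+\frac{\cc}{2}\sigma\Big)\Theta\Big],
\end{equation}
and all the integrals converge absolutely.
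\end{prop}

\subsection{Integrability}

Fix compact intervals $I,I'\subset(0,\infty)$ and let $E_z$ be the event that $\capa K\in I$, $z\in U$ and $G(z)\in I'$. By the distortion theorems there is $\rho=\rho(I,I')>0$ such that $\dist(z,K)\geq4\rho$ and $|z|\leq1/\rho$ on $E_z$. On this event $a_0=\fh(z)+O(1)$ for frames with $g(0)=z$. Let
\[
\bQ_z:=e^{-\xi\fh(z)}1_{E_z}\,\bP .
\]

\begin{lem}\label{lem-int}
The following hold uniformly in $z$.
\begin{enumerate}
\item[(i)] If $X\geq0$ is a function of $h$ modulo additive constants, then $\bQ_z[X]\preceq\E[X^4]^{1/4}$.
\item[(ii)] For $r<1$, $N>0$ and frames with $g(0)=z$, we have $\bQ_z\big[\exp\big(N\max_{|w|\leq r}|\cH'(w)|\big)\big]\preceq1$.
\end{enumerate}
\end{lem}
\begin{proof}
Given $(K,\fh)$, the circle average $Y=h^U_\rho(z)$ is a centered Gaussian variable whose variance is bounded on $E_z$. By~\eqref{eqn-markov},~\eqref{eqn-time},~\eqref{eqn-window} and H\"older's inequality,
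\[
\bQ_z[e^{-\xi Y}X^2]\preceq\bP\big[e^{-\xi h_\rho(z)}X^21_{\capa K\in I}\big]\preceq\E[X^4]^{1/2}.
\]
Taking $X=1$ and using the symmetry of $Y$ gives $\bQ_z[e^{\xi Y}]\preceq1$. Now (i) follows from the Cauchy--Schwarz inequality.

For (ii), the terms of~\eqref{eqn-H} other than $\fh\circ g$ form a harmonic function whose oscillation on each compact subset of $\D$ is bounded, by the distortion theorems. By the maximum principle, it is therefore enough to bound the exponential moments of the oscillation of $\fh$ on a level curve $\{G=\eta\}$, for fixed $\eta>0$. On $E_z$, this curve lies in a fixed bounded set, at distance at least some $\rho'>0$ from $K$. Let $\omega$ be a smooth radial mollifier supported in $B_{\rho'/2}(0)$. On the curve, $\fh=h*\omega-h^U*\omega+\gamma\eta$. The oscillation of the first term is bounded by a function of $h$ modulo constants which has Gaussian tails, so (i) applies to it. Given $(K,\fh)$, the maximum of $|h^U*\omega|$ on the curve has Gaussian tails with uniform constants.
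\end{proof}

\subsection{Proof of the Ward identity}

\begin{proof}[Proof of Proposition~\ref{prop-ward}]
Absolute convergence follows from Lemma~\ref{lem-int}. The first identity in~\eqref{eqn-ward} is the invariance of Haar measure. For the second, let $\chi$ be smooth with compact support and $\int\chi=1$, and put $\widetilde\Theta=\Theta\,\chi(\log\capa K)$. Choose $I$ and $I'$ so that their interiors contain all values of $\capa K$ and $G(z)$ on the support of $\widetilde\Theta$, and let $\rho$ be as above.
\medskip

\noindent\textit{Step 1: deforming the field.} Fix $z$ and $\theta$, and let $V=\C\setminus\ol{B_\rho(z)}$. For small deterministic $t$, define
\[
h^{(t)}:=h\circ\Phi_t^{-1}+Q\log|(\Phi_t^{-1})'|\qquad\text{on }V .
\]
Let $F=R^2|R|^{-2}\widetilde\Theta$, evaluated at the frame $(z,\theta)$, and set $F=0$ if $z\notin U$. By locality, and since $H$ is determined by the field near $K$, the variable $F$ is a function $F(h)$ of $h|_V$. We will see in Step 2 that the law of $h^{(t)}$ is equivalent to that of $h|_V$, so $F(h^{(t)})$ is well defined.

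Both $F(h)$ and $F(h^{(t)})$ vanish outside $E_z$ when $t$ is small. On $E_z$, conformal covariance shows that the filled ball of $h^{(t)}$ is $\Phi_t(K)$. If $\widetilde g$ is a frame for it and $\psi=\widetilde g^{-1}\circ\Phi_t\circ g$, then near $\partial\D$,
\[
h^{(t)}\circ\widetilde g+Q\log|\widetilde g'|=\big(H+(2Q-\gamma)G\circ g+h^U\circ g\big)\circ\psi^{-1}+Q\log|(\psi^{-1})'| .
\]
The map $\psi$ is determined by $K$ and is analytic across $\partial\D$. So the terms containing $G$ and $h^U$ have zero boundary values, and the harmonic function attached to $(h^{(t)},\widetilde g)$ is given by the rule~\eqref{eqn-Ht}.

Let $\cK$ denote $\partial_t$ at $t=0$ under $h\mapsto h^{(t)}$, with $(z,\theta)$ held fixed. By the previous paragraph and the chain rule,
\begin{equation}\label{eqn-chain}
\cD=R^2\cK+(\cD z)\,\partial_z+(\cD\theta)\,\partial_\theta .
\end{equation}
The expansions~\eqref{eqn-schiffer} and~\eqref{eqn-psi} are uniform on $E_z$. Hence, for suitable constants $r<1$ and $N$,
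\[
|F(h^{(t)})-F(h)|\preceq|t|\,e^{-\xi\fh(z)}\exp\Big(N\max_{|w|\leq r}|\cH'(w)|\Big)1_{E_z}.
\]
By Lemma~\ref{lem-int} and dominated convergence, $\partial_t\bP[F(h^{(t)})]$ at $t=0$ equals $\bP[\cK F]$.
\medskip

\noindent\textit{Step 2: the Gaussian density.} Put $e(\zeta)=1/(\zeta-z)$. Modulo additive constants, $h^{(t)}$ is a Gaussian field. Its mean and covariance differ from those of $h$ by
\begin{equation}\label{eqn-meancov}
\re\Big[t\Big(\frac\gamma z\,e(\zeta)+Q\,e(\zeta)^2\Big)\Big]+O(|t|^2)\qquad\text{and}\qquad-\re\big[t\,e(\zeta)e(\zeta')\big]+O(|t|^2),
\end{equation}
respectively. Both differences are smooth in $t$ and harmonic in each space variable on $\widehat\C\setminus\ol{B_{\rho/2}(z)}$.

Modulo constants, $h^\C|_V$ is the sum of a zero-boundary GFF and an independent series in $\re(\rho e)^n$ and $\im(\rho e)^n$, $n\geq1$, whose coefficients are independent Gaussians of variance $1/n$. Passing to $h^{(t)}$ changes only the mean vector and the covariance matrix of these coefficients. The changes are of order $|t|$ and decay exponentially in the indices. The explicit formula for a Gaussian density then shows that the two laws are equivalent, and that the density is differentiable at $t=0$ in $L^p$ for every $p<\infty$.

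Let $\mathfrak k$ be the harmonic extension of $h^\C|_V$ to $B_\rho(z)$, and let $j=2\partial\mathfrak k(z)$ and $j'=2\partial^2\mathfrak k(z)$. The covariances of $j$ and $j'$ with $h^\C(\zeta)$, for $\zeta\in V$, are $e(\zeta)$ and $e(\zeta)^2$ modulo constants, and $\E[j^2]=0$. So by~\eqref{eqn-meancov} the density is $1+2\re(t\tau)+o(|t|)$, where
\[
\tau=\frac Q2j'+\frac{\gamma}{2z}j-\frac14j^2 .
\]
By Lemma~\ref{lem-int} and the Cauchy--Schwarz inequality, we may integrate this expansion against $F$. We get
\begin{equation}\label{eqn-gauss}
\bP[\cK F]=\bP[\tau F].
\end{equation}
Let $J=j-\gamma/z$ and $J'=j'+\gamma/z^2$ be the analogues of $j$ and $j'$ for $h$ itself. Since $\gamma Q/2-\gamma^2/4=1$,
\begin{equation}\label{eqn-tau}
\tau=T-\frac1{z^2},\qquad\text{where}\qquad T:=\frac Q2J'-\frac14J^2 .
\end{equation}

\noindent\textit{Step 3: integrating over frames.} Apply~\eqref{eqn-chain} to $\widetilde\Theta$ and integrate against $\bM$. We use~\eqref{eqn-gauss} for the first term and ordinary integration by parts for the other two. This gives
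\begin{equation}\label{eqn-div}
\bM[\cD\widetilde\Theta]=\bM\big[(R^2\tau-\Delta)\widetilde\Theta\big],\qquad \Delta:=\cK(R^2)+\partial_z(\cD z)+\partial_\theta(\cD\theta)+\cD\log|R|^{-2}.
\end{equation}
We compute the four terms of $\Delta$ from~\eqref{eqn-Dz}. We have $\cD\theta=\frac1{2i}(c_2^2-4c_3)$, and $c_2^2-4c_3$ is proportional to $e^{2i\theta}$. So
\[
\partial_\theta(\cD\theta)=c_2^2-4c_3=-\cD\log|R|^{-2},
\]
and the last two terms cancel. To move $z$ with $\theta$ fixed, replace $g$ by $g\circ M_t$, which moves $z$ by $Rt$ to first order, and then rotate $\D$ by the angle $-\im(2c_2t)$. This yields
\[
\partial_z\log|R|=\frac{c_2}{R},\qquad \partial_z(c_2R)=3c_3-2c_2^2 .
\]
Consequently,
\[
\partial_z(\cD z)=6c_2^2-9c_3+\frac{2c_2R}{z}-\frac{R^2}{z^2}.
\]
Applying~\eqref{eqn-chain} to $\log|R|$ gives
\[
\cK(R^2)=2R^2\,\cK\log|R|=2\cD\log|R|-2(\cD z)\frac{c_2}{R}=7c_2^2-4c_3-\frac{2c_2R}{z}.
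\]
Adding these, $\Delta=-13\sigma-R^2/z^2$. By~\eqref{eqn-tau},
\begin{equation}\label{eqn-13}
R^2\tau-\Delta=R^2T+13\sigma .
\end{equation}
The cancellation of the terms $R^2/z^2$ is the reason for placing a $\gamma$-singularity at the center of the ball.
\medskip

\noindent\textit{Step 4: conditioning on the ball.} For fixed $(z,\theta)$, the variable $\widetilde\Theta$ is determined by $(K,\fh)$, so we may replace $T$ by its conditional expectation. By~\eqref{eqn-markov}, the conditional means of $J$ and $J'$ are $\cJ=2\partial(\fh-\gamma G)(z)$ and $\cJ'=2\partial^2(\fh-\gamma G)(z)$. The conditional mean of $(J-\cJ)^2$ is $4\partial_\zeta\partial_{\zeta'}$ at $(z,z)$ of the difference between the Green's functions of $U$ and of $B_\rho(z)$. Hence $R^2$ times it equals
\[
2\,\partial_w\partial_{w'}\log\frac{g(w)-g(w')}{w-w'}\bigg|_{w=w'=0}=2\sigma .
\]
So the conditional expectation of $R^2T$ is $\frac Q2R^2\cJ'-\frac14R^2\cJ^2-\frac12\sigma$. Expanding $(\fh-\gamma G)\circ g+Q\log|g'|$ at $0$ gives
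\[
\widehat a_1=R\cJ+2Qc_2,\qquad \widehat a_2=\tfrac12R^2\cJ'+c_2R\cJ+Q(3c_3-2c_2^2),
\]
and therefore
\[
Q\widehat a_2-\tfrac14\widehat a_1^{\,2}=\tfrac Q2R^2\cJ'-\tfrac14R^2\cJ^2+3Q^2\sigma .
\]
Since $13-\frac12-3Q^2=\cc/2$, the conditional expectation of~\eqref{eqn-13} is $Q\widehat a_2-\frac14\widehat a_1^{\,2}+\frac\cc2\sigma$.
\medskip

\noindent\textit{Step 5: removing the cutoff.} We have $\capa K=|\operatorname{Res}_ug|/(1-|u|^2)$, and passing from $g$ to $g_t$ multiplies the residue by $\psi_t'(u)$. So $\cD\log\capa K$ is a smooth function of $u$ alone. By~\eqref{eqn-scale} and $\int\chi'=0$, the term of $\bM[\cD\widetilde\Theta]$ in which $\cD$ acts on $\chi$ vanishes. Applying~\eqref{eqn-scale} to the remaining terms of~\eqref{eqn-div} gives~\eqref{eqn-ward}.
\end{proof}

\section{The covariance matrix}
\label{sec-gram}

We now prove Proposition~\ref{prop-gram}. We weight $\bM_0$ by $e^{-\xi a_0}$ and by a function of $x$ which is close to $e^{-kx}$. By the definition of $k$, this can be done so that the mass sits at large $x$, where the Ward identity takes a simple form.

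\subsection{Choice of the weight}

For a smooth function $\phi\geq0$ with compact support in $(1,\infty)$, define a probability measure and an error variable by
\[
\la F\ra:=\frac{\bM_0[e^{-\xi a_0}\phi(x)F]}{\bM_0[e^{-\xi a_0}\phi(x)]},\qquad \mathcal E:=e^{-x}+\Big|\frac{\phi'(x)}{\phi(x)}+k\Big| .
\]

\begin{lem}\label{lem-weight}
There is a sequence of such functions $\phi$ along which $\la\mathcal E^4\ra\to0$.
\end{lem}
\begin{proof}
Let $\eta\in(0,1/2)$ and $x_0=1/\eta$. Take
\[
\phi(x)=\frac{e^{-kx}\,\kappa(x)^4}{\cosh(\eta(x-n))},
\]
where $\kappa$ is a smooth cutoff with $|\kappa'|\leq2$, which equals $1$ on $[x_0+1,n']$ and vanishes outside $[x_0,n'+1]$. Then $\mathcal E\leq2\eta+4|\kappa'|/\kappa$. So $\la\mathcal E^4\ra$ is at most a constant times
\[
\eta^4+\Big(\int\phi\,d\nu\Big)^{-1}\int_{[x_0,x_0+1]\cup[n',n'+1]}\frac{e^{-kx}}{\cosh(\eta(x-n))}\,\nu(dx).
\]
By~\eqref{eqn-k}, there are arbitrarily large $n$ such that $\int\phi\,d\nu\geq e^{-\eta n/2}$ for all $n'>n+1$. The integral over $[x_0,x_0+1]$ is at most $e^{-\eta n}$ times a constant depending on $\eta$. For fixed $n$, the integral over $[n',n'+1]$ tends to zero as $n'\to\infty$, again by~\eqref{eqn-k}. Choose $\eta$ small, then $n$ large, then $n'$ large.
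\end{proof}

\subsection{The Ward identity in the limit}

We use the variables
\[
A:=u\,a_1,\qquad B:=u^2a_2,\qquad Z:=u^2\sigma,\qquad \mathcal N:=1+|A|+|B|^{1/2}.
\]
Note that $|Z|\leq1$. For polynomials in these variables, give $A$ and $\bar A$ degree $1$, give $B$ and $\bar B$ degree $2$, and give $Z$ and $\bar Z$ degree $0$. Define two derivations $L$ and $D$ by
\begin{equation}\label{eqn-table}
\begin{aligned}
LA&=2B-A,& L\bar A&=\bar A-2Q,& L\bar B&=2\bar B-\bar A,& L\bar Z&=2\bar Z,\\
&& D\bar A&=-A-\bar A,& D\bar B&=4Q-2\bar B,& D\bar Z&=1-2\bar Z.
\end{aligned}
\end{equation}
By~\eqref{eqn-L} and~\eqref{eqn-D}, these are the formulas for $u\cL$ and $u^2\cD$, except that factors $|u|^2$ or $|u|^4$ have been dropped from the action on the conjugate variables. These factors are $1+O(\mathcal E)$. With $\ell$ as in~\eqref{eqn-m}, let
\begin{equation}\label{eqn-X}
X_1:=\frac\xi2A-\ell,\qquad X_2:=X_1^2-\xi B+\ell,\qquad X_3:=(Q-\xi)B-\frac14A^2+\frac\cc2Z+2\ell .
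\end{equation}
We write $\alpha\approx\alpha'$ if $|\alpha-\alpha'|\preceq\la\mathcal E\mathcal N^3\ra$, with a constant which does not depend on $\phi$.

\begin{lem}\label{lem-ibp}
For each polynomial $P$ in $\bar A,\bar B,\bar Z$ of degree at most $2$,
\begin{equation}\label{eqn-ibp}
\la X_1P\ra\approx\la LP\ra,\qquad \la X_2P\ra\approx\la L^2P-LP\ra,\qquad \la X_3P\ra\approx\la DP\ra .
\end{equation}
\end{lem}
\begin{proof}
From~\eqref{eqn-L} and~\eqref{eqn-D} we get $u\cL x=-|u|^2$ and $u^2\cD x=|u|^2(1+|u|^2)$.

Let $\widetilde P$ be a polynomial in $A,\bar A,\bar B,\bar Z$ of degree at most $3$. The first identity in~\eqref{eqn-ward}, with $\Theta=e^{-\xi a_0}\phi(x)\,u\widetilde P$, reads
\[
\Big\la u\cL\widetilde P+\Big(-1-\frac\xi2A-|u|^2\frac{\phi'}{\phi}\Big)\widetilde P\Big\ra=0 .
\]
Hence $\la X_1\widetilde P\ra\approx\la L\widetilde P\ra$, which includes the first claim. Applying this to $X_1P$, $LP$ and $P$ gives
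\[
\la(X_1^2-LX_1-X_1)P\ra\approx\la X_1LP\ra-\la X_1P\ra\approx\la L^2P-LP\ra .
\]
Since $LX_1=\xi B-X_1-\ell$, the left side is $\la X_2P\ra$.

The second identity in~\eqref{eqn-ward}, with $\Theta=e^{-\xi a_0}\phi(x)\,u^2P$, reads
\[
\Big\la u^2\cD P+\Big(2+\xi B+|u|^2(1+|u|^2)\frac{\phi'}{\phi}\Big)P\Big\ra=\Big\la u^2\Big(Q\widehat a_2-\frac14\widehat a_1^{\,2}+\frac\cc2\sigma\Big)P\Big\ra .
\]
By~\eqref{eqn-hat}, the factor multiplying $P$ on the right is $QB-\frac14A^2+\frac\cc2Z+O(\mathcal E\mathcal N)$. The factor multiplying $P$ on the left is $\xi B-2\ell+O(\mathcal E)$. This proves the third claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-gram}]
We work along the sequence of Lemma~\ref{lem-weight}.
\medskip

\noindent\textit{Step 1: the errors tend to zero.} We have
\[
X_2=\frac{\xi^2}{4}A^2-\xi B+O(\mathcal N),\qquad X_3=-\frac14A^2+(Q-\xi)B+O(1).
\]
The determinant of the coefficients of $A^2$ and $B$ is $\frac\xi4(\xi Q-\xi^2-1)$. It is not zero, because $\xi Q\leq1$ by Proposition~\ref{prop-growth}. So $\mathcal N^4\preceq|X_2|^2+|X_3|^2+\mathcal N^2$. Apply~\eqref{eqn-ibp} with $P=\bar X_2$ and $P=\bar X_3$. The polynomials on the right sides have degree at most $2$, so
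\[
\la\mathcal N^4\ra\preceq\la\mathcal N^2\ra+\la\mathcal E\mathcal N^3\ra\leq\la\mathcal N^4\ra^{1/2}+\la\mathcal E^4\ra^{1/4}\la\mathcal N^4\ra^{3/4}.
\]
For each $\phi$ the left side is finite by Lemma~\ref{lem-int}. Hence it is bounded along the sequence, and $\la\mathcal E\mathcal N^3\ra\to0$. From now on, $\approx$ therefore means equality up to $o(1)$.
\medskip

\noindent\textit{Step 2: the entries.} Taking $P=1$ in~\eqref{eqn-ibp} gives $\la X_i\ra\approx0$ for $i=1,2,3$. From~\eqref{eqn-table} and~\eqref{eqn-X},
\begin{align*}
L\bar X_1&=\bar X_1+m,\\
L\bar X_2&=2\bar X_2+2(m+1)\bar X_1,\\
L\bar X_3&=2\bar X_3+2\bar X_1-2\ell,\\
D\bar X_3&=-2\bar X_3+4Q^2+\tfrac\cc2+4m+\tfrac12|A|^2 .
\end{align*}
The first identity in~\eqref{eqn-ibp} now gives
\[
\la X_1\bar X_1\ra\approx m,\qquad \la X_1\bar X_2\ra\approx0,\qquad \la X_1\bar X_3\ra\approx-2\ell .
\]
We have $(L^2-L)\bar X_2=L\bar X_2+2(m+1)L\bar X_1$ and $(L^2-L)\bar X_3=L\bar X_3+2L\bar X_1$. So the second identity gives
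\[
\la X_2\bar X_2\ra\approx2m(m+1),\qquad \la X_2\bar X_3\ra\approx2m-2\ell=-2\xi Q .
\]
Finally, $A=2(X_1+\ell)/\xi$, so $\la|A|^2\ra\approx4(m+\ell^2)/\xi^2$, and the third identity gives
\[
\la X_3\bar X_3\ra\approx4Q^2+\frac\cc2+4m+\frac{2}{\xi^2}(m+\ell^2).
\]
Thus~\eqref{eqn-gram} is the limit of the positive semidefinite matrices $(\la X_i\bar X_j\ra)_{1\leq i,j\leq3}$.
\end{proof}

\end{document}
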